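# Stability of flocking in the kinetic Vicsek equation at every noise level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ordered states of the spatially inhomogeneous kinetic Vicsek equation with normalized alignment are nonlinearly asymptotically stable. This holds in every dimension $n\ge2$, at every noise level, for local or nonlocal interaction, on every flat torus and on $\mathbb R^n$. The equation conserves no momentum and has no known entropy. We compensate by using the generalized collision invariants of Degond and Motsch to reduce spectral stability, at all frequencies at once, to four incompatible scalar inequalities.

## 1. The problem and the results

The kinetic version [DM] of the Vicsek model is

$$
\partial_tf+\omega\cdot\nabla_xf=\Delta_\omega f-\kappa\nabla_\omega\cdot\big(f\,\nabla_\omega(\omega\cdot\Omega_f)\big),\qquad
\Omega_f=\frac{J_f}{|J_f|},\quad J_f=K*_x\!\int\omega f\,d\omega .\tag{1}
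$$

Here $\omega\in\mathbb S^{n-1}$, $n\ge2$, and $\kappa>0$ is the ratio of alignment strength to noise. The kernel $K$ is an even probability measure on $\mathbb R^n$ with finite second moment. This includes Vicsek's ball and the local case $K=\delta_0$.

The *flocks* are the steady states $M_\Omega\propto e^{\kappa\omega\cdot\Omega}$, $|\Omega|=1$. Since (1) is homogeneous in $f$, we normalize $\int M_\Omega\,d\omega=1$. The problem is whether flocks are stable under perturbations that depend on $x$.

**Previous results.**

- For spatially homogeneous solutions, exponential convergence to a flock is due to Figalli, Kang and Morales [FKM]. See also [KM], and [FL, DFL] for other alignment laws.
- For inhomogeneous solutions, Gamba and Kang [GK] constructed weak solutions assuming a priori that the flux does not vanish. Briant, Diez and Merino-Aceituno [BDM] proved local well-posedness. Jiang, Xiong and Zhang [JXZ] studied the hydrodynamic limit on finite time intervals.
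- Kang and Morales [KM] point out that the stability question is untreated, the obstacles being the lack of momentum conservation and of a dissipative functional. Griette and Motsch [GM] observed convergence to a flock numerically.
- The closest stability theorems concern non-normalized alignment, with $J_f$ in place of $\Omega_f$. Merino-Aceituno, Schmeiser and Winter [MSW] treat the ordered states of a BGK model, just above the ordering threshold and on a sufficiently small torus. Gu and He [GH] treat a regime where transport dominates the interaction. Bouin and Frouvelle [BF] treat all tori and $\mathbb R^n$, for the isotropic state.

To my knowledge, neither linear nor nonlinear stability of the flocks of (1) in large domains was known for any $\kappa$. We prove both for all $\kappa$.

Fix an integer $m>n/2$ and let $\mathcal H=H^m_xL^2_\omega$. Solutions are weak solutions with $f-M_\Omega\in C_t\mathcal H\cap L^2_{t,\rm loc}H^m_xH^1_\omega$.

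**Theorem 1.** Let $n\ge2$, $\kappa>0$ and $|\Omega|=1$.

(a) On any flat torus, suppose that $f_0$ has mean density one and that $\mathcal E_0=\|f_0-M_\Omega\|_{\mathcal H}$ is sufficiently small. Then (1) has a unique global solution, and for some unit vector $\Omega_\infty$,
$$\|f(t)-M_{\Omega_\infty}\|_{\mathcal H}\le Ce^{-ct}\mathcal E_0,\qquad |\Omega_\infty-\Omega|\le C\mathcal E_0 .$$

(b) On $\mathbb R^n$, suppose that $\mathcal E_0=\|f_0-M_\Omega\|_{\mathcal H\cap L^1_xL^2_\omega}$ is sufficiently small. Then (1) has a unique global solution, and
$$\|f(t)-M_\Omega\|_{\mathcal H}\le C(1+t)^{-n/4}\mathcal E_0 .$$

In both cases $|J_f|$ stays bounded away from zero.

The constants are not explicit. We make no claim about large data or about the non-normalized model, in which travelling bands are observed [GM].

**The linearized operator.** Take $\Omega=\mathbf e=(0,\dots,0,1)$, $M=M_{\mathbf e}$ and $\mu=\omega_n$. Write $\langle\cdot\rangle$ for the average against $M$, and $\|\cdot\|$ for the norm of $L^2(M)$. Set

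$$A=-M^{-1}\nabla_\omega\cdot M\nabla_\omega,\qquad L=\kappa/\langle\mu\rangle,\qquad z_j=\sqrt L\,\omega_j\quad(j<n).$$

The $z_j$ are orthonormal. Let $P$ be the orthogonal projection onto their span. Linearizing with $f=M(1+g)$ gives, at wavevector $k$,

$$\mathcal L_{k,b}\,g=-i(k\cdot\omega)g-A(g-bPg),\qquad b=\widehat K(k)\in[-1,1].$$

Throughout, $\eta=\min(|k|,1)$.

**Theorem 2.** For $k\ne0$ and $b\in[-1,1]$, the operator $\mathcal L_{k,b}$ has no spectrum in the closed right half-plane, and

$$\|(i\tau-\mathcal L_{k,b})^{-1}\|\le C(n,\kappa)\,\eta^{-2}\qquad(\operatorname{Im}\tau\le0).\tag{2}$$

If also $1-b\le B|k|^2$, then $\|e^{t\mathcal L_{k,b}}\|\le Ce^{-c\eta^2t}$, where $C,c>0$ depend only on $n,\kappa,B$.

**Method.** Degond and Motsch introduced the *generalized collision invariants* $\psi_j=A^{-1}z_j$ to derive a formal fluid limit. We use the defect between $z_j$ and a multiple of $\psi_j$. This defect is the only obstruction to $L^2$ dissipation. Testing the equation against it confines the microscopic part of a neutral mode to an explicit ball (§3), and four test functions show that this is impossible (§4).

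## 2. Estimates for the von Mises measure

### 2.1 Moments

Let $\langle\cdot\rangle_j$ be the average on $[-1,1]$ with density proportional to $(1-\mu^2)^{j+(n-3)/2}e^{\kappa\mu}$. For functions of $\mu$ we have $\langle\phi\rangle_0=\langle\phi\rangle$ and $\langle\phi\rangle_1=\langle z_1^2\phi\rangle$. Put $c_j=\langle\mu\rangle_j$ and $L_j=\kappa/c_j$, so that $L_0=L$. Integration by parts gives

$$\langle1-\mu^2\rangle_j=\frac{n-1+2j}{L_j},\qquad L_j=n+2j+\kappa c_{j+1},\qquad L_j\operatorname{Var}_j\mu=1-\kappa(c_j-c_{j+1}).$$

For $j\ge1$ the last expression equals $L_j-L_{j-1}-1$. Hence $L_j$ increases, $c_j$ decreases, and $0<L_j\operatorname{Var}_j\mu<1$ for all $j$. Define

$$w=\kappa c_1=L-n,\qquad h=L_1-L-1,\qquad \nu=\kappa\mu-w,\qquad \delta=\langle\nu\rangle .$$

Then $h,\delta\in(0,1)$, $w<\kappa<L$, $\kappa^2=wL_1$, and

$$\delta=\frac{w(1+h)}L,\quad \langle\nu\rangle_1=0,\quad\langle\nu^2\rangle_1=wh,\quad \operatorname{Var}_0\nu=\frac{L_1\delta(1-\delta)}{1+h}\le\frac{3L}8.\tag{3}$$

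We treat two polarizations together. Let $z=z_1$. In the *in-plane* case put $z'=z_1$ and $\iota=1$. In the *out-of-plane* case, which requires $n\ge3$, put $z'=z_2$ and $\iota=0$. Set

$$v_0=zz'-\iota,\qquad\sigma=\|v_0\|,\qquad\chi=\frac{1+2\iota}{n+1}\le1 .$$

Given $\mu$, the vector $(\omega_1,\dots,\omega_{n-1})$ is uniform on a sphere. This gives

$$\langle z^2z'^2\phi(\mu)\rangle=\chi L\langle(1-\mu^2)\phi\rangle_1,\qquad \sigma^2=(1+2\iota)L/L_1-\iota,\tag{4}$$

$$\|\nabla v_0\|^2=2(1+\iota)L-\frac{4(1+2\iota)L}{L_1},\qquad \|(I-P)(z'v_0)\|^2=\frac{(3+12\iota)L^2}{L_1L_2}-\frac{(1+2\iota)^2L^2}{L_1^2}.$$

Since $L>2$, $L+1<L_1<L+2$ and $L_2>L_1$, it follows that

$$\tfrac12\le L/L_1\le\sigma^2\le L/2,\qquad\|\nabla v_0\|^2\le2L\sigma^2,\qquad\|(I-P)(z'v_0)\|^2\le3\sigma^2.\tag{5}$$

### 2.2 Spectral gaps

Write $[u,v]=\langle\nabla u\cdot\nabla\bar v\rangle$ and $\|u\|_A^2=[u,u]$. Let $X$ be the space of real $H^1$ functions that are $L^2(M)$-orthogonal to $1,z_1,\dots,z_{n-1}$. Define

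$$\|F\|_*=\sup\{|\langle Fu\rangle|:u\in X,\ \|u\|_A\le1\},\qquad X_1=\{z\phi(\mu)\in X\}.$$

We decompose functions into *sectors* according to their spherical harmonic degree $l$ in $(\omega_1,\dots,\omega_{n-1})$. For $n=2$ only $l=0,1$ occur. Different sectors are orthogonal for $\|\cdot\|$, $\|\cdot\|_A$ and $\|\cdot\|_*$. Put

$$G=\max\{n+1,\ L+\tfrac23\},\qquad\lambda=n-1+\frac n{n+1}G,\qquad\beta^2=\frac{\chi L}{G\lambda}.$$

From these definitions,

$$\lambda\ge2n-1\ge3,\qquad\lambda\ge\tfrac23(L+2),\qquad\lambda\beta^2\le\chi,\qquad\beta^2\le\frac{G-2/3}{G(1+2G/3)}\le\frac7{27}.\tag{6}$$

**Lemma 3.**

(a) For $u\in X$, $\|u\|_A^2\ge\frac L2\|u\|^2$. If $u$ has no $l=0$ component, then $\|u\|_A^2\ge\lambda\|u\|^2$.

(b) For $u\in X_1$, $\langle\kappa(1-\mu)u^2\rangle\le2\|u\|_A^2$.

(c) For $u\in X_1$, $\|z'u\|_*\le\beta\sqrt\lambda\,\|u\|\le\beta\|u\|_A$.

*Proof.* Let $A_d=-(1-\mu^2)\partial_\mu^2+(d\mu-\kappa(1-\mu^2))\partial_\mu$, the radial part of $A$ on $\mathbb S^d$. If $Y$ is a homogeneous harmonic polynomial of degree $l$ in $\omega_1,\dots,\omega_{n-1}$, then

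$$A(Y\phi)=Y\big(A_{n-1+2l}+l(l+n-2)+l\kappa\mu\big)\phi .\tag{7}$$

We use two classical devices. The first is the intertwining $(A_d\phi)'=(A_{d+2}+2\kappa\mu+d)\phi'$. The second is Barta's principle: if $(A_d+V)\varphi\ge E\varphi$ for some smooth $\varphi>0$, then $A_d+V\ge E$.

For $E\ge0$, take $\varphi'/\varphi=(E\mu-2\kappa)/(d+2)$. Then

$$\frac{(A_{d+2}+2\kappa\mu)\varphi}\varphi=E\mu^2+(1-\mu^2)\Big(\frac{(2\kappa-E\mu)(d\kappa+E\mu)}{(d+2)^2}-\frac E{d+2}\Big).$$

So $A_{d+2}+2\kappa\mu\ge E$, and $A_d$ has spectral gap at least $d+E$, provided that

$$2d\kappa^2-|d-2|E\kappa-E^2\ge(d+2)(d+3)E.\tag{8}$$

First take $d=n-1$ and $E=w/2$. Use $\kappa^2=wL_1$, $\kappa\le L_1-1$, $w\le L_1-d-2$ and $L_1\ge d+3$. The left side of (8), divided by $w$, is then at least

$$2d(d+3)-\tfrac12|d-2|(d+2)-\tfrac14\ \ge\ \tfrac12(d+2)(d+3).$$

So the gap in sector $0$ is at least $n-1+w/2\ge L/2$.

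Next take $d=n+1$ and $E=(w-\frac13)_+$. Only $w>\frac13$ needs checking. Using $E\le w$, $\kappa\le(w+L_1)/2$ and $L_1\ge w+d$, we see that (8) follows from

$$(d+1)w^2+\big(\tfrac12d^2-\tfrac{11}3d-\tfrac{19}3\big)w+\tfrac12d^2+\tfrac43d+2\ge0 .$$

For $d=3$ this polynomial is $4w^2-\frac{77}6w+\frac{21}2$. For $d\ge4$ it is at least $5w^2-13w+15$. Both have negative discriminant.

Hence $A_{n+1}$ has gap at least $G$, and by (7), $A\ge G+n-1\ge\lambda$ in sector $2$. The same bound holds for $l>2$, because the angular part of the Dirichlet form increases with $l$.

Barta's principle with $\varphi=e^{-\kappa\mu}$ gives $A_{n+1}\ge-(n+1)\kappa\mu$. So the sector $1$ operator $A_{n+1}+n-1+\kappa\mu$ dominates both $n-1+\frac n{n+1}A_{n+1}$ and $-n\kappa\mu$. The first bound completes (a). The second, with $\kappa\le\frac32\lambda$, gives (b).

For (c), write $u=z\phi$ with $\langle\phi\rangle_1=0$. Out of plane, $z'u$ lies in sector $2$, and (4) gives $\|z'u\|_*^2\le\chi L\|u\|^2/G$.

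In plane, $z^2\phi$ has components in sectors $0$ and $2$. For $U=U(\mu)$,

$$\langle z^2\phi U\rangle^2=\operatorname{Cov}_1(\phi,U)^2\le\|u\|^2\,\frac{\langle z^2|\nabla U|^2\rangle}G\le\frac{L\|u\|^2\|U\|_A^2}{(n-1)G}.$$

By (4), the sector $2$ component has squared $L^2$ norm at most $(\chi-\frac1{n-1})L\|u\|^2$. Adding the two contributions again gives $\chi L\|u\|^2/G$. ∎

By (3), (5) and Lemma 3(a),

$$\|\nu\|_*^2\le\tfrac34,\qquad\|v_0\|_*\le\sigma,\qquad\|z'v_0\|_*\le\sigma,\qquad \|\nu z\|_*^2\le\epsilon_0^2:=wh/\lambda.\tag{9}$$

### 2.3 Bounds uniform in $n$ and $\kappa$

**Lemma 4.** We have $\epsilon_0^2\le0.3$. In plane, also $\epsilon_0\le\sigma/2$ and $\delta\le0.68\,\sigma^2$.

*Proof.* We use a Riccati comparison, as is customary for ratios of Bessel functions. Let a dot denote $\kappa\,d/d\kappa$. Since $dc_1/d\kappa=\operatorname{Var}_1\mu$, we have $\dot w=w(1+h)$ and $\dot L_1=(1-h)L_1$. For $\Phi=2wh-(1-h)(n+2+2h)$ this gives

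$$\dot h=-(1-h^2)-\Phi,\qquad\dot\Phi=-(2w+n-1+3h)\Phi+2(1-h^2)(1-h-w).$$

Wherever $\Phi\ge0$ we have $w\ge1-h$, and so $\dot\Phi\le0$. Since $\Phi\to0$ as $\kappa\to0$, we conclude that $\Phi\le0$.

Hence some $y\in[h,1)$ solves $2wy=(1-y)(n+2+2y)$. Then

$$\frac L{L_1}\ge\frac L{L+1+y}=1-\frac{2y}{n+2},\qquad\delta\le\frac{w(1+y)}L=\frac{(1-y)(n+2+2y)}{n+2-2y}.$$

Also $\lambda\ge\frac23w+\frac{25}{18}n$ and $wy\le\frac n2(1-y)(2+y)$. With the in-plane value of $\sigma$, we obtain

$$\sigma^2\ge2-\tfrac32y,\qquad\delta\le\frac{(1-y)(2+y)}{2-y},\qquad\epsilon_0^2\le\frac{9y(1-y)(2+y)}{12+19y-6y^2}.$$

The three claims therefore follow from the positivity of

$$30y^3+24y^2-41y+12,\qquad90y^3-9y^2-104y+48,\qquad101y^2-120y+36 .$$

Since $y^3\ge\frac43y^2-\frac49y$, the two cubics dominate $64y^2-\frac{163}3y+12$ and $111y^2-144y+48$. All three quadratics have negative discriminant. ∎

## 3. Reduction by the generalized collision invariant

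Let $\psi=A^{-1}z$, which has the form $z\phi(\mu)$. Its key property is that $[u,\psi]=\langle uz\rangle=0$ for all $u\in X$. Define

$$\gamma=1/\langle z\psi\rangle,\qquad r=z-\gamma\psi\in X_1,\qquad\epsilon=\|r\|_A .$$

For real $v$, define $\Pi v\in X$ by $[\Pi v,u]=[v,u]$ for all $u\in X$. Then $\Pi z=r$. By (7), $Az=(L-1+\nu)z$. Thus

$$[u,r]=\langle\nu zu\rangle\ \ (u\in X),\qquad0<\epsilon=\|\nu z\|_*\le\epsilon_0,\qquad\gamma=L-1-\epsilon^2\ge0.7.\tag{10}$$

Consider real affine functions

$$\zeta=\alpha+\xi\nu+qz',\qquad\text{and put}\quad T=\|\zeta r\|_*/\epsilon .\tag{11}$$

Note that $\langle\zeta r\rangle=0$.

**Proposition 5.** There are no $\zeta\not\equiv0$ of the form (11), $\rho\in\mathbb R$ and $b,s\in[0,1]$ such that, for all smooth real $v$,

$$\Big|\big\langle\zeta(\rho+z-(1-b)r)v\big\rangle-\frac b2\big\langle\zeta r\,(sv+(1-s)\Pi v)\big\rangle\Big|\le\frac{b\epsilon}2\Big(s\|\zeta v\|_*^2+(1-s)T^2\|\Pi v\|_A^2\Big)^{1/2}.\tag{12}$$

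We prove this in §4. First we deduce from it that

$$\eta^2\|g\|\le C\|(i\tau-\mathcal L_{k,b})g\|\qquad(\tau\in\mathbb R,\ k\ne0,\ |b|\le1).\tag{13}$$

After a rotation about $\mathbf e$, at most one of $k_1,\dots,k_{n-1}$ is nonzero. Reflections in the other transverse coordinates commute with $\mathcal L_{k,b}$, so we may assume that $g$ is even or odd under each of them. After relabelling coordinates and multiplying $g$ by a phase, $Pg=az$ with $a\ge0$, and $\zeta=\tau+k\cdot\omega$ has the form (11).

Suppose that (13) fails. Then there is a sequence, of fixed polarization, with $\|g\|=1$ and $F=(i\tau-\mathcal L_{k,b})g=o(\eta^2)$. Put $N=|\tau|+|k|$ and $N_0=\min(N,1)\ge\eta$. Decompose

$$g=\rho+a\big(z-(1-b)r\big)+u,\qquad\rho\in\mathbb C,\quad u=u_1+iu_2,\quad u_1,u_2\in X .$$

The equation for $g$ reads

$$i\langle\zeta g\bar v\rangle+[u,v]+a(1-b)\gamma\langle z\bar v\rangle=\langle F\bar v\rangle.\tag{14}$$

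Define $R\in X$ by $[R,\cdot]=\langle\zeta r\,\cdot\rangle$ on $X$, so that $\|R\|_A=\epsilon T$. The real parts of (14) with $v=g$ and $v=r$ are

$$\|u\|_A^2+ab[u_1,r]+a^2(1-b)\gamma=o(N_0^2),\qquad[u_1,r]=[u_2,R]+o(N_0^2).$$

Set

$$s=\frac{T^2}{1+T^2},\qquad\tilde u_1=u_1+\frac{ab}2sr,\qquad\tilde u_2=u_2+\frac{ab}2(1-s)R .$$

Completing squares and using $(1-s)T^2=s$, we get

$$\|\tilde u_1\|_A^2+\|\tilde u_2\|_A^2+a^2(1-b)\gamma=\tfrac14a^2b^2\epsilon^2s+o(N_0^2).\tag{15}$$

Pass to a subsequence along which $a,b,\rho,s$ and $\zeta/N$ converge. The limit of $\zeta/N$ is nonzero.

Suppose that $a\to0$. Since $s\le CN_0^2$, (15) gives $\|u\|_A+a(1-b)=o(N_0)$. Dividing (14) by $N$ then gives $\rho\to0$, contradicting $\|g\|=1$.

So $\lim a>0$. By (15), $(1-\lim b)\gamma\le\epsilon^2/4$, and hence $\lim b>0$.

Now take the imaginary part of (14) for real $v$, and express $u$ through $\tilde u_1,\tilde u_2$. By Cauchy–Schwarz and (15),

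$$\big|\langle\zeta v\tilde u_1\rangle+[\tilde u_2,v]\big|\le\Big(\frac{ab\epsilon}2\sqrt s+o(N_0)\Big)\big(\|\zeta v\|_*^2+\|\Pi v\|_A^2\big)^{1/2}.$$

Use $[R,v]=\langle\zeta r\,\Pi v\rangle$, $s=(1-s)T^2$ and $N_0(1+N)\le2N$. Dividing by $aN$ and passing to the limit yields (12) for $\lim\zeta/N$ and $\lim\operatorname{Re}\rho/a$. This contradicts Proposition 5, so (13) holds.

## 4. Proof of Proposition 5

Assume (12). Replacing $\zeta$ by $-\zeta$, we may assume $\xi\ge0$. Reflecting $z'$, which in plane also replaces $\rho$ by $-\rho$, we may assume $q\ge0$.

Suppose that $v\in X$ or $v=1$. Since $|\langle\zeta rv\rangle|\le\epsilon\|\zeta v\|_*$, (12) implies

$$\big|\langle\zeta(\rho+z-r/2)v\rangle\big|\le\frac\epsilon2\max\{\|\zeta v\|_*,\ T\|v\|_A\}.\tag{16}$$

### 4.1 Four test functions

**The function $v=1$.** In plane, (16), (9) and Lemma 4 give

$$|(\alpha+\delta\xi)\rho+q|\le0.24\,\xi.\tag{I}$$

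**The function $v=z$.** Put $\theta=\langle\zeta r^2\rangle/\epsilon^2$, so that $|\theta|\le T$. We have $\langle\zeta rz\rangle=\xi\epsilon^2$. By Lemma 3(a) and (5),

$$\|\zeta z\|_*^2\le\xi^2\epsilon^2+2q^2\sigma^2/L\le0.3\xi^2+q^2 .$$

Apply (12), and note that $\frac{1-s}2+\sqrt{s+\frac{1-s}4}\le\frac{25}{24}$. This gives

$$-D\le\alpha+\iota q\rho\le0.3\xi+D,\qquad D=\tfrac{25}{24}\max\Big\{0.3T,\ \tfrac12\sqrt{0.09\xi^2+0.3q^2}\Big\}.\tag{II}$$

**The function $v=r$.** Here (16) gives $|2\xi-\theta|\le T$. Put $p=(\alpha+(\kappa-w)\xi)/\lambda$. Since $0\le\kappa-w\le L_1/4\le\frac38\lambda$,

$$\alpha/\lambda\le p\le\alpha/\lambda+\tfrac38\xi.\tag{17}$$

Let $S$ be the self-adjoint operator on $(X_1,[\cdot,\cdot])$ with quadratic form $\langle(\alpha+\xi\nu)u^2\rangle$. Write $p_\pm=\max(\pm p,0)$. Because $\alpha+\xi\nu=\lambda p-\xi\kappa(1-\mu)$, Lemma 3(a,b) gives $-p_--2\xi\le S\le p_+$. Therefore

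$$S^2\le p_+^2+(2\xi-p_++p_-)(p_+-S).$$

Also $\theta\epsilon^2=[Sr,r]$, and Lemma 3(c) gives $\epsilon^2T^2\le\|Sr\|_A^2+\beta^2q^2\epsilon^2$. With $Y=2\xi-p_+$ and $Z=p_+-\theta\ge0$, we obtain

$$(Y+Z)^2\le T^2\le\beta^2q^2+p_+^2+(Y+p_-)Z .$$

This has two consequences. First, $T^2\le\beta^2q^2+p_+^2+\frac14(T+p_-)^2$. Second, either $Y<p_-$ or $Y^2\le\beta^2q^2+p_+^2$. When $p\ge0$, both alternatives give $4\xi(\xi-p)\le\beta^2q^2$. Using (17), and writing $\xi_0=4\alpha_+/(5\lambda)$, we conclude:

$$
\begin{aligned}
p\ge0:&\quad\xi\le\xi_0+\sqrt{\xi_0^2+\tfrac25\beta^2q^2},&&T^2\le\tfrac43(\beta^2q^2+p^2);\\
p<0:&\quad\xi\le\tfrac12\max\{\beta q,|p|\},&&T\le\tfrac13\big(|p|+\sqrt{4p^2+12\beta^2q^2}\big).
\end{aligned}\tag{III}
$$

**The function $v=v_0$.** By parity and (4),

$$\langle\zeta(\rho+z)v_0\rangle=q\sigma^2-\iota\delta\xi\rho,\qquad\langle\zeta rv_0\rangle=-q\chi L\langle\mu^2zr\rangle .$$

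By (7), $A(\nu z)=z\big((2n-w)\nu+2\kappa^2\mu^2+\text{const}\big)$. Pairing with $r$ and using (10) and (6),

$$2\kappa^2\langle\mu^2zr\rangle=wh-(2n-w)\epsilon^2\ge(\lambda-2n)\epsilon_0^2\ge-\epsilon_0^2 .$$

Since $\epsilon_0^2/\kappa^2\le1/(3L_1)$, (5) gives $\langle\zeta rv_0\rangle\le q\sigma^2/6$.

Under $z_j\mapsto-z_j$ for all $j$, the even part of $\zeta v_0$ is $\alpha v_0+\xi z'\nu z-\iota\xi\nu$ and the odd part is $qz'v_0$. Lemma 3(c) gives $\|z'\nu z\|_*\le\lambda\beta\epsilon_0$, and (9) bounds the other terms. Put $\Gamma=\epsilon_0/\sigma$ and $\Lambda=\Gamma\sqrt{L/2}$. Dividing (16) by $\sigma^2$ and using (5),

$$\frac{11}{12}q\le\frac{\iota\delta\xi\rho}{\sigma^2}+\max\{\Lambda T,H\},\qquad H=\frac\Gamma2\sqrt{\big(|\alpha|+\Gamma\lambda\beta\xi+\iota\sqrt{3/2}\,\xi\big)^2+q^2}.\tag{IV}$$

Finally, (6) gives

$$\Lambda^2\beta^2\le\tfrac34\chi\Gamma^2,\qquad\Lambda/\lambda\le\tfrac38\Gamma.\tag{18}$$

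### 4.2 The four inequalities are incompatible

Inequalities (I)–(IV) are homogeneous in $\zeta$. We use $\lambda\ge3$, $\beta^2\le7/27$, $\lambda\beta^2\le1$ and $0<\delta<1$ throughout. All decimal bounds are rounded in the safe direction.

**Step 1: $|\alpha|\le\frac32q$.** Otherwise normalize $|\alpha|=1$, so that $q<\frac23$ and $\beta q\le0.34$.

- If $\alpha=1$, then (17) and (III) give $\xi\le0.61$, $p\le0.563$ and $T\le0.76$. So $D\le0.24$, and (I) gives $-\iota\rho\le0.82$. Then (II) yields $1\le\frac23(0.82)+0.183+0.24<1$.
- If $\alpha=-1$, then $\xi\le0.22$ and $T\le0.57$. So $D\le0.24$, and (I) gives $\iota\rho\le1$. Then (II) yields $1\le\frac23+0.24<1$.

Both are absurd. If $q=0$, we now have $\alpha=0$, and (III) gives $\xi=0$, so $\zeta\equiv0$. We may therefore normalize $q=1$, with $|\alpha|\le1.5$.

**Step 2: the in-plane case.** Here $\Gamma\le\frac12$. By (18), $\Lambda^2\beta^2\le\frac3{16}$ and $\Lambda/\lambda\le\frac3{16}$.

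If $\alpha\ge0$, then (III) gives $\xi\le0.914$, and (I) forces $\rho<0$.

If $\alpha<0$, then (III) gives $\xi\le0.323$ and $T\le0.85$, so $D\le0.29$. By (I) and (II),

$$(|\alpha|-\delta\xi)\rho\le1.078,\qquad|\alpha|-0.29\le\rho\le|\alpha|+0.387 .$$

Hence $|\alpha|<1.35$, because $1.027\cdot1.06>1.078$. Likewise $\rho<1.46$, because $0.75\cdot1.46>1.078$.

We obtain the following upper bounds. The columns $\lambda\beta\xi$, $\Lambda|p|$ and $\Lambda T$ come from multiplying (17) and (III) by $\lambda\beta$ or by $\Lambda$. The last column uses $\delta\le0.68\sigma^2$.

| Case | $\lvert\alpha\rvert$ | $\xi$ | $\lambda\beta\xi$ | $\Lambda\lvert p\rvert$ | $\Lambda T$ | $H$ | $\delta\xi\rho/\sigma^2$ |
|---|---|---|---|---|---|---|---|
| $\alpha\ge0$ | 1.5 | 0.914 | 1.5 | 0.5 | 0.77 | 0.88 | 0 |
| $\alpha<0\le p$ | 1.35 | 0.323 | 0.633 | 0.103 | 0.52 | 0.58 | 0.321 |
| $p<0$ | 1.35 | 0.255 | 0.5 | 0.254 | 0.62 | 0.54 | 0.254 |

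The right side of (IV) is at most $0.88$, $0.901$ and $0.874$ respectively. Each is less than $11/12$, a contradiction.

**Step 3: the out-of-plane case.** Now $n\ge3$, so $\chi\le\frac14$, $\sigma^2=L/L_1\ge\frac35$ and $\Gamma^2\le\frac12$. From (III) we get $\xi\le0.914$, $\lambda\beta\xi\le1.5$ and $T\le1.14$. Then (II) gives $|\alpha|\le0.64$.

By (18), $\Lambda^2\beta^2\le\frac3{16}$ and $\Lambda|\alpha|/\lambda\le\frac3{16}\cdot1.35$. So the bounds on $\Lambda T$ in the table remain valid, and $\Lambda T\le0.77$. Direct substitution gives $H\le0.7$. This again contradicts (IV). ∎

## 5. Proof of Theorem 2

**The resolvent.** Fix $k\ne0$. The operator $\mathcal L_{k,b}$ is a bounded perturbation of $-A$. Its spectrum is therefore discrete, and its resolvent exists and tends to zero at infinity in the right half-plane, uniformly in $b$.

By (13), no eigenvalue lies on the imaginary axis. So the number of eigenvalues in the right half-plane does not depend on $b\in[-1,1]$. For $b=0$ the operator is dissipative and this number is zero. The maximum principle now extends (13) to (2).

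**A growth bound.** Assume $1-b\le B|k|^2$ and write $S_k(t)=e^{t\mathcal L_{k,b}}$. We claim that

$$\|S_k(t)\|\le Ce^{C\eta^2t}.\tag{19}$$

For $|k|\ge1$ this follows from the estimate

$$\operatorname{Re}\langle\bar g\,\mathcal L_{k,b}g\rangle\le-\|g\|_A^2+C\|g\|^2,\tag{20}$$

which holds uniformly in $k$ because $AP$ is bounded.

For $|k|\le1$, let $V=\operatorname{span}(1,z_1,\dots,z_{n-1})$, and let $g^\perp$ be the component of $g$ orthogonal to $V$. The generalized invariants define a projection onto $V$,

$$Qg=\langle g\rangle+\gamma\sum_j\langle\psi_jg\rangle z_j .$$

We have $\mathcal L_{0,1}g=-Ag^\perp$, $Q\mathcal L_{0,1}=0$ and $g=Qg+(I-Q)g^\perp$.

The restriction of $Q\,(k\cdot\omega)$ to $V$ is symmetric. Indeed, its only off-diagonal entries couple $1$ and $z_j$, and both equal $k_j/\sqrt L$. Hence, along the linear flow,

$$\frac d{dt}\big(\|Qg\|^2+\|g^\perp\|^2\big)\le-2\|g^\perp\|_A^2+C|k|\,\|g^\perp\|\,\|g\|+C|k|^2\|g\|^2\le C|k|^2\|g\|^2 .$$

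This proves (19).

**Decay.** The Gearhart–Prüss theorem [P] states that a strongly continuous semigroup on a Hilbert space decays exponentially if the resolvent of its generator exists and is uniformly bounded on the right half-plane. Apply it to the orthogonal direct sum of the semigroups $S_k(t/\eta^2)$ over all admissible $(k,b)$ with $k\neq0$. This sum is a strongly continuous semigroup by (19), and its resolvent is bounded by (2). Thus $\|S_k(t)\|\le Ce^{-c\eta^2t}$. ∎

We shall also need two refinements. By Lemma 3(a), $\|S_0(t)-Q\|\le Ce^{-t}$. For $|k|\le1$ we have $\|\mathcal L_{k,b}-\mathcal L_{0,1}\|\le C|k|$. Comparing $S_k$ with $S_0$ by Duhamel's formula, in both orders, gives

$$
\begin{aligned}
\|S_k(t)g\|&\le Ce^{-c\eta^2t}\|Qg\|+C(\eta e^{-c\eta^2t}+e^{-ct})\|g\|,\\
\eta\|S_k(t)g\|+\|(S_k(t)g)^\perp\|&\le C(\eta e^{-c\eta^2t}+e^{-ct})\|g\|.
\end{aligned}\tag{21}
$$

For $|k|\ge1$ these bounds are immediate from Theorem 2.

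## 6. Proof of Theorem 1

The hypotheses on $K$ give $0\le1-\widehat K(k)\le B|k|^2$, so Theorem 2 applies.

### 6.1 The nonlinearity

With $f=M(1+g)$, equation (1) becomes $\partial_tg=\mathcal Lg+\mathcal N(g)$, where

$$\mathcal N(g)=\kappa\nabla^*\Big[g\,\nabla_\omega\big(\omega\cdot(\Omega_f-\mathbf e)\big)+\nabla_\omega\big(\omega\cdot(\Omega_f-\mathbf e-\Omega^{(1)})\big)\Big].$$

Here $\nabla^*$ is the adjoint of $\nabla_\omega$ in $L^2(M)$, and $\Omega^{(1)}$ is the part of $\Omega_f$ linear in $g$.

The vector $\Omega_f$ is a smooth function of $\langle\omega\,K*g\rangle$ near zero. Thus $\mathcal N(g)(x)=\mathcal B(g(x),K*g(x))$, where $\mathcal B:L^2_\omega\times L^2_\omega\to H^{-1}_\omega$ is smooth near zero and vanishes there to second order. Since $H^m_x$ is an algebra, for small $g,g'$,

$$\|\mathcal N(g)-\mathcal N(g')\|_{H^m_xH^{-1}_\omega}\le C(\|g\|_{\mathcal H}+\|g'\|_{\mathcal H})\|g-g'\|_{\mathcal H}.$$

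Together with (20), a contraction argument gives the following. For each $t_0$, sufficiently small data have a unique solution on $[0,t_0]$, and

$$\sup_{t\le t_0}\|g(t)-e^{t\mathcal L}g_0\|_{\mathcal H}\le C(t_0)\|g_0\|_{\mathcal H}^2.\tag{22}$$

Smallness in $\mathcal H$ keeps $J_f$ uniformly close to $c_0\mathbf e$.

The generalized invariants also cancel the leading nonlinear term. If $g=g'=\rho+\sum a_jz_j\in V$, then

$$\Omega_f=\mathbf e+(1-\rho)\Omega^{(1)}-\tfrac12|\Omega^{(1)}|^2\mathbf e+O(\|g\|^3).$$

The terms containing $\rho$ cancel in the quadratic part of $\mathcal B(g,g)$. What remains has mean zero and is even in $(z_j)$, so $Q$ annihilates it. Consequently, for all small $g,g'\in L^2_\omega$,

$$\|Q\mathcal B(g,g')\|\le C(\|g\|+\|g'\|)(\|g^\perp\|+\|g-g'\|)+C\|g\|^3.\tag{23}$$

### 6.2 The torus

We re-centre the equilibrium repeatedly, as in [MSW]. Nonzero wavevectors are bounded away from zero, and $g_0$ has zero total mass. By Theorem 2 and the bound on $S_0(t)-Q$,

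$$\Big\|e^{t\mathcal L}g_0-\sum a_jz_j\Big\|_{\mathcal H}\le Ce^{-ct}\mathcal E_0\qquad\text{for some }a\in\mathbb R^{n-1},\ |a|\le C\mathcal E_0 .$$

Let $\Omega'$ be the direction of $(\sqrt L\,a/\kappa,\,1)$. Then $M_{\Omega'}=M(1+\sum a_jz_j)+O(|a|^2)$, so (22) gives

$$\|f(t_0)-M_{\Omega'}\|_{\mathcal H}\le\big(Ce^{-ct_0}+C(t_0)\mathcal E_0\big)\mathcal E_0,\qquad|\Omega'-\Omega|\le C\mathcal E_0 .$$

Choose $t_0$ large and then $\mathcal E_0$ small, so that the factor in parentheses is at most $\frac12$. The constants do not depend on $\Omega$, and mass is conserved, so the step can be iterated. The successive directions converge geometrically, which proves (a).

### 6.3 The whole space

We use time-weighted norms, following the classical approach of Ukai and Kawashima. On an interval of existence $[0,t_*]$, put

$$\mathcal E=\sup_{t\le t_*}\Big[(1+t)^{n/4}\|g\|_{\mathcal H}+(1+t)^{(n+1)/4}\big(\|g^\perp\|_{L^2}+\|\eta\hat g\|_{L^2}\big)\Big],\qquad W=\mathcal E_0+\mathcal E^2 .$$

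While $\mathcal E$ is small, (23) and $|1-\widehat K|\le C\eta$ give

$$\|\mathcal N\|_{H^m_xH^{-1}_\omega\cap L^1_xH^{-1}_\omega}\le CW(1+t)^{-n/2},\qquad\|Q\mathcal N\|_{L^1_x}\le CW(1+t)^{-n/2-1/4}.$$

For a large constant $C_0$, split $g=g_1+g_2$, where

$$\partial_tg_1=(\mathcal L-C_0)g_1+\mathcal N(g),\quad g_1(0)=g_0,\qquad g_2(t)=C_0\int_0^te^{(t-t')\mathcal L}g_1(t')\,dt' .$$

By (20), for every $k$,

$$\|\hat g_1(t)\|^2\le e^{-t}\|\hat g_0\|^2+C\int_0^te^{-(t-t')}\|\widehat{\mathcal N}(t')\|_{H^{-1}_\omega}^2\,dt' .$$

Hence $\|g_1\|_{\mathcal H}+\sup_k\|\hat g_1\|\le CW(1+t)^{-n/2}$.

For $|k|\le1$ we have $\|Q\mathcal L_{k,b}\|\le C|k|$. Applying $Q$ to the equation for $g_1$ therefore gives

$$\|Q\hat g_1\|\le CW\big[(1+t)^{-n/2-1/4}+|k|(1+t)^{-n/2}\big].$$

Insert these bounds in (21). Use the bounds uniform in $k$ when $|k|\le1$, and the $\mathcal H$ bound when $|k|>1$. We find

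$$\|g_2\|_{\mathcal H}\le CW(I_1+I_2),\qquad\|g_2^\perp\|_{L^2}+\|\eta\hat g_2\|_{L^2}\le CWI_2,$$

where, because $n\ge2$,

$$
\begin{aligned}
I_1&=\int_0^t(1+t-t')^{-n/4}(1+t')^{-n/2-1/4}\,dt'\le C(1+t)^{-n/4},\\
I_2&=\int_0^t(1+t-t')^{-n/4-1/2}(1+t')^{-n/2}\,dt'\le C(1+t)^{-n/4-1/2}\log(2+t).
\end{aligned}
$$

Thus $\mathcal E\le C(\mathcal E_0+\mathcal E^2)$, with $C$ independent of $t_*$. For small $\mathcal E_0$, continuity and (22) give a global solution with $\mathcal E\le2C\mathcal E_0$. This proves (b). ∎
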